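\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\co}{\operatorname{co}}
\newcommand{\lc}{\operatorname{lc}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ol}{\overline}

\title{The exact Brunn--Minkowski inequality for non-convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\allowdisplaybreaks

\begin{document}
\maketitle

\begin{abstract}
We determine, in every dimension, the minimum of $|A+B|$ over compact sets $A,B\subset\R^d$ for which $|A|$, $|B|$ and $|\co(B)|$ are prescribed. This solves a problem of Ruzsa, who settled the case $d=1$. We deduce the exact bound for iterated sumsets: if $|\co(A)|=\rho|A|$, then the $k$-fold sumset of $A$ has volume at least $\sum_{j=1}^k\big(j^d-(j-\rho)_+^d\big)|A|$.
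\end{abstract}

\section{Introduction}

For compact sets $A,B\subset\R^d$ of positive volume, the Brunn--Minkowski inequality reads
$$|A+B|^{1/d}\geq |A|^{1/d}+|B|^{1/d},$$
and equality requires both sets to be convex. A set $B$ that fills only part of its convex hull $\co(B)$ should therefore have larger sumsets. Ruzsa \cite{Ruz97,Ruz06} raised the problem of finding the best lower bound for $|A+B|$ in terms of $|A|$, $|B|$ and $|\co(B)|$. He solved it for $d=1$ \cite{Ruz91} (see also \cite{dR}). For general $d$, he showed \cite{Ruz97} that as $|A|\to\infty$ the term $|B|^{1/d}$ can be replaced by $(1-o(1))|\co(B)|^{1/d}$.

Much of the later work concerns sets close to equality. For $|A|=|B|$ and $t\in(0,1)$, closeness is measured by
$$\delta=\delta_t(A,B):=\frac{|tA+(1-t)B|}{|A|}-1.$$
Christ \cite{Chr} proved that small $\delta$ forces $A$ and $B$ to be nearly convex, and Figalli and Jerison \cite{FJ17} made this quantitative. For $A=B$, bounds linear in $\delta$ were found in \cite{FJ21,vHST22}, with the best constants for hypographs in dimension at most four in \cite{vHST23}. For distinct sets, $t\le 1/2$ and small $\delta$, Figalli, van Hintum and Tiba \cite{FvHT} proved
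$$|\co(A)\setminus A|+|\co(B)\setminus B|\leq t^{-O(d^8)}\delta|A|.$$
Van Hintum and Keevash \cite{vHK} showed for $t\le1/2$ that $\delta<t^d$ is precisely the range in which $|\co(A\cup B)|/|A|$ stays bounded after a translation, and they found the corresponding threshold for iterated sumsets.

Here we solve Ruzsa's problem in all dimensions and for all values of the three volumes. Write $x_+=\max\{x,0\}$, and for $\rho\geq1$ put
$$\Phi_\rho(\lambda):=\sum_{j=0}^\infty\Big((\lambda-j)_+^d-(\lambda-j-\rho)_+^d\Big).$$
This function is an increasing bijection of $[0,\infty)$, with $\Phi_\rho(\lambda)=\lambda^d$ for $\lambda\le 1$.

\begin{thm}\label{main}
Let $A,B\subset\R^d$ be compact sets of positive volume. Define $\rho$ and $\lambda$ by $|\co(B)|=\rho|B|$ and $|A|=\Phi_\rho(\lambda)|B|$. Then
$$|A+B|\geq\Phi_\rho(\lambda+1)|B|=|A|+\Big((\lambda+1)^d-(\lambda+1-\rho)_+^d\Big)|B|.$$
Equality is attained for every $d\ge1$, $\rho\geq1$ and $\lambda>0$.
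\end{thm}

For $\rho=1$ this is the Brunn--Minkowski inequality, and for $d=1$ it is Ruzsa's theorem. The form of the bound allows it to be iterated without loss. We write $k\cdot A$ for the sum of $k$ copies of $A$, and $kA$ for the dilate.

\begin{thm}\label{iterated}
Let $A\subset\R^d$ be a compact set of positive volume with $|\co(A)|=\rho|A|$. Then for every $k\geq1$,
$$|k\cdot A|\geq\sum_{j=1}^k\Big(j^d-(j-\rho)_+^d\Big)|A|.$$
Equality is attained for every $d$, $k$ and $\rho$.
\end{thm}

In particular, $|k\cdot A|<(1^d+\dots+k^d)|A|$ implies $|\co(A)|<k|A|$. So the best constant in \cite[Theorem 1.2]{vHK} is $k$, whatever the dimension. The case $d=1$ of Theorem~\ref{iterated} is the continuous form of a theorem of Lev \cite{Lev}, given in \cite[Section 2]{vHK}.

\begin{rmk}
By approximation with compact subsets, both theorems extend to bounded measurable sets, with inner measure for the sumsets. They concern the hull of each set separately; we do not consider $\co(A\cup B)$.
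\end{rmk}

Theorem~\ref{main} gives the optimal bound on each of the two hulls as a function of $\delta_t(A,B)$. For the set with the larger weight, the bound has a closed form.

\begin{cor}\label{heavy}
Let $t\in(0,1/2]$, and let $A,B\subset\R^d$ be compact sets of equal positive volume with $\delta:=\delta_t(A,B)<t^d$. Then
$$|\co(B)\setminus B|\leq\frac{t-(t^d-\delta)^{1/d}}{1-t}\,|B|.$$
Equality is attained for every $\delta\in[0,t^d)$.
\end{cor}

We also obtain the exact threshold for a set of arbitrary weight to have a bounded hull.

\begin{cor}\label{light}
Given $t\in(0,1)$, define $\lambda>0$ and $\Gamma_{d,t}$ by
$$\sum_{j=0}^\infty(\lambda-j)_+^d=\Big(\frac{1-t}{t}\Big)^d,\qquad \Gamma_{d,t}:=t^d(\lambda+1)^d+(1-t)^d-1.$$
If $A,B\subset\R^d$ are compact sets of equal positive volume with $\delta_t(A,B)<\Gamma_{d,t}$, then $|\co(A)|<(\lambda+1)|A|$. The constant $\lambda+1$ is best possible, and $|\co(A)|/|A|$ can be arbitrarily large when $\delta_t(A,B)=\Gamma_{d,t}$.
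\end{cor}

As $t\to0$ we have $\Gamma_{d,t}\sim((d+1)t)^{d/(d+1)}$. Thus the set with the smaller weight keeps a bounded hull far beyond the threshold $t^d$.

One family of examples gives equality throughout. Let
\begin{equation}\label{example}
\begin{gathered}
K=\{x\in[0,\infty)^d:x_1+\dots+x_{d-1}+\rho x_d\leq1\},\qquad B=K\cup\{e_d\},\\
A_\lambda=\bigcup_{j=0}^{\lfloor\lambda\rfloor}\big(je_d+(\lambda-j)K\big).
\end{gathered}
\end{equation}
Then $|\co(B)|=\rho|B|$, $A_1=B$ and $A_\lambda+B=A_{\lambda+1}$. In the slab $j\le x_d<j+1$, the set $A_\lambda$ agrees with $je_d+(\lambda-j)K$. Summing over the slabs gives $|A_\lambda|=\Phi_\rho(\lambda)|B|$.

Section~\ref{1dsec} contains the one-dimensional tools. Sections~\ref{simplexsec}--\ref{cubesec} give three ways of simplifying $B$, which are combined in Section~\ref{mainsec} to prove Theorem~\ref{main}. The other results are deduced in Section~\ref{corsec}.

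The plan is to deform $B$ into the example \eqref{example}. The main obstacle is that ordinary compressions shrink the convex hull. Our first step replaces $\co(B)$ by a simplex of the same volume whose vertices belong to $B$. It encodes sets as spaces of Laurent polynomials and passes to leading exponents, as in the theory of Newton--Okounkov bodies \cite{Oko,KK}. We do this in characteristic two, where the identity $(f+g)^2=f^2+g^2$ preserves the vertices (Lemma~\ref{frobenius}). The second step compresses along lines that join a vertex to another point of $B$, until $B$ has a property that we call being tapered (Lemma~\ref{taper}). The third step works modulo the lattice generated by the vertices. There a tapered set can be compressed all the way to $K$ (Proposition~\ref{cube}). We then return to $\R^d$ one coordinate at a time. Reduction modulo a difference of two points of $B$ goes back to Ruzsa \cite{Ruz91} and is also central in \cite{vHK}. Our use of compressions follows the tradition of Bollob\'as and Leader \cite{BL91,BL96}.

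\section{Compressions in one dimension}\label{1dsec}

We use Raikov's inequality \cite{Rai}: if $X,Y$ are non-empty measurable subsets of a circle of length $c$, and one of them is open, then $|X+Y|\geq\min\{c,|X|+|Y|\}$.

Let $\T=\R/\Z$. For a bounded open set $X\subset\R$ and an integer $j\geq0$, let $X^{(j)}\subset\T$ be the open set of classes that contain more than $j$ points of $X$. Put
$$X^*:=\bigcup_{j\geq0}\big(j,\;j+|X^{(j)}|\big).$$
This operation preserves measure and inclusions, and $Y^*=(0,|Y|)$ for $Y\subset(0,1)$. The following lemma is a relative of \cite[Lemma 2.1]{vHK} that allows $X$ to have any length.

\begin{lem}\label{stack}
Let $X,S\subset\R$ and $Y\subset(0,1)$ be bounded open sets.
\begin{enumerate}[(a)]
\item If $X+\{0,1\}\subset S$, then $X^*+1\subset S^*$.
\item If $X+Y\subset S$, then $X^*+Y^*\subset S^*\cup\Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) holds because $X^{(j)}\subset S^{(j+1)}$. For (b), assume $Y\neq\emptyset$, fix $j$ with $X^{(j)}\ne\emptyset$, and put $\ell=|X^{(j)}|+|Y|\le2$. It suffices to show that $|S^{(j)}|\geq\min\{1,\ell\}$ and $|S^{(j+1)}|\geq\ell-1$. The first bound is Raikov's inequality, since $X^{(j)}+Y\subset S^{(j)}$.

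For the second, let $X'$ consist of the least point of $X$ in each class of $X^{(j)}$, and let $W=X'+Y$. Raikov's inequality in $\R/2\Z$ gives
$$\ell\leq|W\bmod 2|\leq|W^{(0)}|+|W^{(1)}|\leq 1+|W^{(1)}|.$$
Suppose $w<w'$ are points of $W$ in the same class. Writing $w'=x+y$ with $x\in X'$ and $y\in Y$, we see that $S$ has at least $j+1$ points in this class that are at least $w'$. It also contains $w$. Hence $W^{(1)}\subset S^{(j+1)}$, as required.
\end{proof}

\begin{lem}\label{shadow}
Let $X\subset(0,r)$ be open and non-empty, and let $0<\tau<r$. Then
\begin{enumerate}[(a)]
\item $|(X+[-\tau,0])\cap(0,r-\tau)|\geq\min\{|X|,r-\tau\}$,
\item $|(X+[-\tau,\tau])\cap(0,r)|\geq\min\{|X|+\tau,r\}$.
\end{enumerate}
The bound (b) also holds for $\tau\ge r$.
\end{lem}

\begin{proof}
In each part we may assume that some point $w$ of the interval is not covered. In (a), $X$ then avoids $[w,w+\tau]$, so the set contains the disjoint sets $X\cap(0,w)$ and $(X\cap(w+\tau,r))-\tau$. In (b), we may assume by symmetry that $X$ meets $(0,w)$. With $s=\sup(X\cap(0,w))$, the set contains the disjoint sets $X$ and $(s,s+\tau)$. The last assertion is trivial.
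\end{proof}

The last lemma concerns parallel chords of a square. Fix $\mu\geq1$. For $0<r<1+\mu$, put
$$m(r)=\min\{r,1\},\qquad I_r=\big((r-\mu)_+,\,m(r)\big).$$
Thus $I_r$ is the range of $x$ on the chord $x+\mu y=r$ of $(0,1)^2$. For open $X\subset I_r$, let $X^\to=(m(r)-|X|,m(r))$.

\begin{lem}\label{chords}
Let $X\subset I_r$, $Y\subset I_s$ and $S\subset I_{r+s}$ be open, where $r+s<1+\mu$. If $(X+Y)\cap I_{r+s}\subset S$, then $(X^\to+Y^\to)\cap I_{r+s}\subset S^\to$.
\end{lem}

\begin{proof}
Let $u=1+\mu-r-s$, so that $I_{r+s}=1-I_u$. Put $Z=1-(I_{r+s}\setminus S)\subset I_u$. Then $1\notin X+Y+Z$. We may assume that $X$, $Y$ and $Z$ have positive measure. The left endpoint of $S^\to$ is $1-m(u)+|Z|$, so we must show
$$|X|+|Y|+|Z|\leq c:=m(r)+m(s)+m(u)-1.$$

Let $r_1\geq r_2\geq r_3$ be the numbers $r,s,u$ in order. If $r_1\leq\mu$, then $c$ is one of $1+m(r_3)$, $1+\mu-r_1$ and $\mu$, so $c\geq1$. If $r_1>\mu$, then $c=r_2+r_3=1-(r_1-\mu)$. In both cases each of $I_r,I_s,I_u$ has length at most $c$, and their left endpoints sum to at least $1-c$. Hence $X+Y+Z\subset(1-c,1+c)$, so $X+Y$ and $1-Z$ remain disjoint in $\R/c\Z$. Raikov's inequality gives $\min\{c,|X|+|Y|\}+|Z|\leq c$. As $|Z|>0$, the bound follows.
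\end{proof}

\section{Replacing the convex hull by a simplex}\label{simplexsec}

From now on $\|x\|$ is the $\ell_1$-norm, $\#X$ is the cardinality of $X$, and
$$O=(0,\infty)^d,\qquad Q=(0,1)^d,\qquad \Delta=\{x\in O:\|x\|<1\},\qquad V=\{0,e_1,\dots,e_d\}.$$

We need Kushnirenko's theorem \cite{Kou}; see \cite{Mon} for a proof in arbitrary characteristic. It says that if $F\subset\Z^d$ is finite with $|\co(F)|>0$, and $u_1,\dots,u_d$ are Laurent polynomials over a field $\Bbbk$ with support $F$ and generic (for instance, independent indeterminate) coefficients, then
$$\dim_\Bbbk\Bbbk[z_1^{\pm1},\dots,z_d^{\pm1}]/(u_1,\dots,u_d)=d!\,|\co(F)|.$$

\begin{lem}\label{frobenius}
Let $F\subset\Z^d$ be finite with $0\in F$, let $P=\co(F)$, and suppose $D:=d!\,|P|>0$. There are a finite set $T\subset\Z^d$ and an inclusion-preserving map $X\mapsto X^\flat$, from finite subsets of $\Z^d$ to finite subsets of $\Z_{\geq0}^d$, such that:
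\begin{enumerate}[(a)]
\item $X^\flat+Y^\flat\subset(X+Y)^\flat$,
\item $\#X\leq D\,\#X^\flat\leq\#(X+T)$,
\item $qV\subset(qF)^\flat$ for $q=1,2,4,8,\dots$,
\item if $q$ is a positive integer and $X\subset qP$, then $\|\alpha\|\leq q$ for all $\alpha\in X^\flat$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Bbbk=\mathbb{F}_2(c_{i,f}:1\le i\le d,\ f\in F)$, where the $c_{i,f}$ are indeterminates. Put
$$R=\Bbbk[z_1^{\pm1},\dots,z_d^{\pm1}],\qquad u_i=\sum_{f\in F}c_{i,f}z^f,\qquad\mathfrak m=(u_1,\dots,u_d),\qquad L=R/\mathfrak m.$$
By Kushnirenko's theorem, $\dim_\Bbbk L=D$. The ring $\mathbb{F}_2[c,z^{\pm1}]/(u_1,\dots,u_d)$ is a domain, because the relations just eliminate the variables $c_{i,0}$. As $L$ is a non-zero localisation of this ring and has finite dimension, $L$ is a field. Thus $\mathfrak m$ is a maximal ideal of the regular $d$-dimensional ring $R$, and it has $d$ generators. It follows that $\bigoplus_n\mathfrak m^n/\mathfrak m^{n+1}$ is a polynomial ring over $L$ in the classes of $u_1,\dots,u_d$.

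Each non-zero $g\in R$ has a non-zero initial form in this polynomial ring. Let $v(g)\in\Z_{\geq0}^d$ be the lexicographically least exponent in that form, and let $\lc(g)\in L$ be its coefficient. Then $v(gh)=v(g)+v(h)$ and $\lc(gh)=\lc(g)\lc(h)$. Let $W_X$ be the $\Bbbk$-span of $\{z^x:x\in X\}$, and define
$$X^\flat=\{v(g):g\in W_X\setminus\{0\}\}.$$
This map preserves inclusions, and (a) holds as $W_XW_Y\subset W_{X+Y}$.

For (b), order exponents by degree and then lexicographically, and filter $W_X$ according to $v$. The quotient at $\alpha$ is isomorphic to the $\Bbbk$-subspace
$$W_{X,\alpha}=\{0\}\cup\{\lc(g):g\in W_X\setminus\{0\},\ v(g)=\alpha\}\subset L.$$
Hence $\#X=\sum_{\alpha\in X^\flat}\dim W_{X,\alpha}\leq D\,\#X^\flat$. Choose $T$ so that $W_T$ maps onto $L$. Multiplying by elements of $W_T\setminus\mathfrak m$ shows that $W_{X+T,\alpha}=L$ for all $\alpha\in X^\flat$. This gives $\#(X+T)\geq D\,\#X^\flat$.

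If $q$ is a power of two, then $W_{qF}$ contains $1$ and each $u_i^q=\sum_fc_{i,f}^qz^{qf}$. As $v(1)=0$ and $v(u_i^q)=qe_i$, this proves (c).

For (d), let $P_n=nP\cap\Z^d$. By (a) and (c), $P_n^\flat$ contains $n\cdot V=\{\beta\in\Z_{\ge0}^d:\|\beta\|\leq n\}$. Suppose $\alpha\in P_q^\flat$ has $\|\alpha\|>q$. Then $P_{2nq}^\flat$ contains both $(2nq)\cdot V$ and $n\alpha+(nq)\cdot V$. As $n\to\infty$, the first set has $(1+o(1))(2nq)^d/d!$ points, and the second has $\Omega(n^d)$ points outside the first. But (b) gives $\#P_{2nq}^\flat\leq(1+o(1))(2nq)^d/d!$, a contradiction.
\end{proof}

\begin{lem}\label{simplex}
Let $A$ and $B$ be non-empty finite unions of cubes $x+[0,1]^d$ with $x\in\Z^d$, and let $D=|\co(B)|/|\Delta|$. There are bounded open sets $A_q\subset\R^d$ and $B_q\subset\Delta$ such that, as $q\to\infty$ through powers of two,
$$D|A_q|\to|A|,\qquad D|B_q|\to|B|,\qquad \limsup D|A_q+(B_q\cup V)|\leq|A+B|.$$
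\end{lem}

\begin{proof}
Translate so that $0\in B$, and apply Lemma~\ref{frobenius} to $F=B\cap\Z^d$. Let $X=qA\cap\Z^d$ and $Y=qB\cap\Z^d$, and put
$$A_q=q^{-1}(X^\flat+Q),\qquad B_q=q^{-1}(Y^\flat+Q)\cap\Delta.$$
By (b), $D\,\#X^\flat\sim q^d|A|$ and $D\,\#Y^\flat\sim q^d|B|$. By (d), intersecting with $\Delta$ affects only $O(q^{d-1})$ of the cubes. This gives the two limits.

By (c), $qV\subset Y^\flat$, and $\{0,1\}^d\subset d\cdot V\subset(d\cdot F)^\flat$. So (a) gives
$$q\big(A_q+(B_q\cup V)\big)\subset X^\flat+Y^\flat+\{0,1\}^d+[0,1]^d\subset(X+Y+d\cdot F)^\flat+[0,1]^d.$$
By (b) again, $D|A_q+(B_q\cup V)|\leq q^{-d}\#(X+Y+d\cdot F+T)\leq|A+B|+o(1)$.
\end{proof}

\section{Tapering}\label{tapersec}

Inequalities between vectors are meant in every coordinate. A \emph{down-set} is a bounded open set $X\subset O$ such that $y\in X$ whenever $y\in O$ and $y\leq x\in X$.

The upper boundary of a down-set is a Lipschitz graph over the hyperplane orthogonal to $(1,\dots,1)$, with Lipschitz constant depending only on $d$. Hence the down-sets in a fixed box form a compact space under the metric $|X\triangle Y|$. The box between two points $y<x$ of $O$ has positive volume, so convergence $X_n\to X$ in this space has two consequences:
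\begin{itemize}
\item each $x\in X$ lies in $X_n$ for large $n$, and so by compactness $\theta X\subset X_n$ for fixed $\theta<1$ and large $n$;
\item if $y\in O$, $y<x$, and $x\in X_n$ for infinitely many $n$, then $y\in X$.
\end{itemize}
By the first of these and Fatou's lemma, the volume of the part of $X+Y$ in a fixed box is a lower semicontinuous function of the down-sets $X$ and $Y$.

For a down-set $X$, define
$$\cC(X):=\{\omega\in\R^d:(X+\tau\omega)\cap O\subset X\text{ for all }\tau\geq0\}.$$

\begin{lem}\label{cone}
The set $\cC(X)$ is a closed convex cone containing $-O$. It is unchanged if the inclusion defining it is only required up to null sets, or is replaced by $(\ol X+\tau\omega)\cap\ol O\subset\ol X$.
\end{lem}

\begin{proof}
Let $x\in X$ and $z=x+\tau\omega\in O$, and choose $x'\in X$ with $x'>x$. To prove $z\in X$, it suffices to find a point of $\ol X$ that exceeds $z$. If $\omega$ is a limit of vectors $\omega'\in\cC(X)$, take $x'+\tau\omega'$. If the inclusion holds up to null sets, take $y+\tau\omega$ for a typical $y$ between $x$ and $x'$. If it holds for closures, take $x'+\tau\omega$.

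Conversely, let $\omega\in\cC(X)$, $x\in\ol X$ and $x+\tau\omega\in\ol O$. For $\theta<1$ and small $\varepsilon\in O$ we have $\theta x+\varepsilon\in X$, so $\theta(x+\tau\omega)+\varepsilon\in X$. Hence $x+\tau\omega\in\ol X$.

Finally, a segment in $O$ with direction $\omega+\omega'$ can be traversed within $O$ by short alternate steps in the directions $\omega$ and $\omega'$. This gives convexity.
\end{proof}

For $\kappa\geq1$, let $v_i=e_i$ for $i<d$ and $v_d=e_d/\kappa$. Put
$$\Lambda_\kappa=\co\{v_1,\dots,v_d\},\qquad K_\kappa=\{x\in O:x_1+\dots+x_{d-1}+\kappa x_d<1\}.$$
A non-empty down-set $B$ is \emph{$\kappa$-tapered} if $y-v_i\in\cC(B)$ for all $y\in B$ and all $i$. It is \emph{tapered} if it is $1$-tapered.

If $B$ is $\kappa$-tapered, then $\ol B-\Lambda_\kappa\subset\cC(B)$ by Lemma~\ref{cone}. As $B$ is bounded, $\cC(B)$ does not meet $O$, and so $B\subset K_\kappa$. If $B$ is tapered, then so is $\theta B$ for $0<\theta<1$, because $\cC(\theta B)=\cC(B)$ and $\theta y\le y$.

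We produce tapered sets with the following compression. Fix $i$ and a point $b$ with $b_i=0$. Parametrise each line parallel to $e_i-b$ by the coordinate $x_i$. For a bounded open set $X\subset\R^d$, let $X^*$ be the result of applying the operation $*$ of Section~\ref{1dsec} on each such line. We call this \emph{shaking from $e_i$ to $b$}. The set $X^*$ is bounded and has volume $|X|$. It is open, since the measure of each layer is a lower semicontinuous function of the line.

\begin{lem}\label{shake}
Let $A\subset\R^d$ and $B\subset\Delta$ be bounded open sets, and let $b\in\ol B\cup\{0\}$ have $b_i=0$. After shaking from $e_i$ to $b$, we have $B^*\subset\Delta$ and $|A^*+(B^*\cup V)|\leq|A+(B\cup V)|$.
\end{lem}

\begin{proof}
Each of our lines that meets $\Delta$ does so in an interval $0<x_i<\ell$ with $\ell\le1$. Hence $B^*\subset\Delta$.

Let $S=A+(B\cup V)$. Lemma~\ref{stack}(b) gives $A^*+B^*\subset S^*\cup\{x:x_i\in\Z\}$. As $A$ is open, $A+b\subset S$. The set $A+e_i$ is obtained from $A+b$ by moving one unit along each line, so Lemma~\ref{stack}(a) gives $A^*+e_i\subset S^*$. Every other $w\in V$ has $w_i=0$, so $A^*+w=(A+w)^*\subset S^*$. As $|S^*|=|S|$, we are done.
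\end{proof}

\begin{lem}\label{taper}
Let $A\subset\R^d$ and $B\subset\Delta$ be non-empty bounded open sets. There is a tapered set $B'$ of volume $|B|$ with the following property. For each $\theta\in(0,1)$, some bounded open set $A'$ of volume $|A|$ satisfies
$$|A'+(\theta B'\cup V)|\leq|A+(B\cup V)|.$$
\end{lem}

\begin{proof}
Let $\mathcal F$ be the family of down-sets $X\subset\Delta$ of volume $|B|$ such that $|A'+(X\cup V)|\leq|A+(B\cup V)|$ for some bounded open $A'$ of volume $|A|$. Let $\sigma$ denote shaking from $e_i$ to $0$ for $i=1,\dots,d$ in turn. This turns any open subset of $\Delta$ into a down-set. By Lemma~\ref{shake}, $\sigma(B)\in\mathcal F$.

Let $B'$ minimise $\int_X\|x\|\,dx$ over the closure of $\mathcal F$, and take $X_n\in\mathcal F$ with $X_n\to B'$. Since $\theta B'\subset X_n$ for large $n$, it remains only to show that $B'$ is tapered.

Fix $i$ and $y\in B'$, and shake from $e_i$ to $b=y-y_ie_i$. For large $n$ we have $b\in\ol{X_n}$, so $\sigma(X_n^*)\in\mathcal F$ by Lemma~\ref{shake}. Shaking subsets of $\Delta$ does not increase $|X\triangle Y|$, so $\sigma((B')^*)$ lies in the closure of $\mathcal F$. As $\|b\|<1$, each of these shakings strictly decreases $\int\|x\|\,dx$, unless it alters the set by a null set only. So $(B')^*$ agrees with $B'$ almost everywhere, and Lemma~\ref{cone} gives $b-e_i\in\cC(B')$. Taking limits,
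\begin{equation}\label{face}
b-e_i\in\cC(B')\qquad\text{for all }b\in\ol{B'}\text{ with }b_i=0.
\end{equation}

Fix $y\in B'$ again. By \eqref{face}, the contraction $b\mapsto y+y_i(b-e_i)$ maps $\{b\in\ol{B'}:b_i=0\}$ to itself. So this set contains its fixed point $b=(y-y_ie_i)/(1-y_i)$. Then $y-e_i=(1-y_i)(b-e_i)\in\cC(B')$, as required.
\end{proof}

\section{Tapered sets in the cube}\label{cubesec}

The aim of this section is the following inequality.

\begin{prop}\label{cube}
Let $B$ be tapered, let $\rho=|\Delta|/|B|$, and write $\Psi(\lambda)=|\lambda K_\rho\cap Q|$. If $\lambda>0$ and $A\subset Q$ is a down-set with $|A|=\Psi(\lambda)$, then
$$|(A+B)\cap Q|\geq\Psi(\lambda+1).$$
\end{prop}

Some hypothesis on $B$ is needed. If $B=\{x\in\Delta:x_d<\varepsilon\}$ and $A=\{x\in Q:x_d<1/2\}$, then adding $B$ gains only $\varepsilon$, whereas the bound asks for a gain of about $d\varepsilon$.

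We first treat the case in which $B$ is a simplex. This is a continuous form of the vertex-isoperimetric inequality in grids (see \cite{BL91}), and we include a proof.

\begin{lem}\label{box}
Let $\Pi=\prod_i(0,L_i)$ and $\psi(\lambda)=|\lambda\Delta\cap\Pi|$. If $\lambda,\tau>0$ and $A\subset\Pi$ is a down-set with $|A|=\psi(\lambda)$, then the down-set $A_\tau:=(A+\tau\Delta)\cap\Pi$ has volume at least $\psi(\lambda+\tau)$.
\end{lem}

\begin{proof}
The case $d=1$ is trivial. Let $d=2$ and $0<a=|A|<|\Pi|$. We claim that
\begin{equation}\label{rate}
\liminf_{\tau\to0^+}\frac{|A_\tau|-a}{\tau}\geq\min\Big\{\sqrt{2a},\,L_1,\,L_2,\,\sqrt{2(|\Pi|-a)}\Big\}=\psi'(\psi^{-1}(a)).
\end{equation}
If $A$ meets every vertical chord of $\Pi$ in a non-empty proper subset, then the left side is at least $L_1$, by Fatou's lemma. The same condition on horizontal chords gives $L_2$. Otherwise there are a vertical and a horizontal chord, each of which is empty or full. As they cross, they are both empty or both full. If they are empty, then $A+\tau\Delta\subset\Pi$ for small $\tau$, and the Brunn--Minkowski inequality gives $\sqrt{2a}$. If they are full, then $(\Pi\setminus A_\tau)-\tau\Delta\subset\Pi\setminus A$ for small $\tau$, and the same inequality gives $\sqrt{2(|\Pi|-a)}$. This proves \eqref{rate}.

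Since $(A_\tau)_{\tau'}\subset A_{\tau+\tau'}$, the increasing function $\tau\mapsto\psi^{-1}(|A_\tau|)$ has lower right derivative at least $1$ as long as $A_\tau\neq\Pi$. This settles $d=2$.

Now let $d\geq3$ and fix $\tau$. Among down-sets $X\subset\Pi$ with $|X|=|A|$ and $|X_\tau|\leq|A_\tau|$, choose one minimising $\int_X\|x\|\,dx$. Fix $i\neq j$, and form a down-set $Y$ by replacing each section of $X$ parallel to $e_i,e_j$ by the section $\{x_i+x_j<r\}$ of the same area. The section of $X_\tau$ over a point $z$ of the remaining coordinates is
$$\bigcup_{y>0,\ \|y\|<\tau}(\text{section of $X$ over $z-y$})_{\tau-\|y\|}.$$
By the planar case, no set in this union gains area when $X$ is replaced by $Y$, and for $Y$ the sets are nested. So $|Y_\tau|\leq|X_\tau|$. The integral of $\|x\|$ strictly decreases unless $Y=X$, so $Y=X$.

Membership of $X$ is therefore invariant under moves within $\Pi$ in the directions $\pm(e_i-e_j)$. Such moves connect any two points of $\Pi$ of equal norm. Hence $X=\lambda\Delta\cap\Pi$, and $|A_\tau|\geq|X_\tau|=\psi(\lambda+\tau)$.
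\end{proof}

Next we define the compressions that turn a tapered set into a simplex. Fix $i<d$. For $\mu\geq1$, a chord of $Q$ parallel to $\mu e_i-e_{i+1}$ is specified by its \emph{level} $r=x_i+\mu x_{i+1}$ and by the remaining $d-2$ coordinates. Parametrised by $x_i$, it is the interval $I_r$ of Section~\ref{1dsec}. For open $X\subset Q$, let $C_\mu X$ be the open set obtained by applying $\to$ on every such chord. The \emph{$\mu$-flattening in position $i$} applies
$$C_1,\ C_2,\ C_4,\ \dots,\ C_{2^n},\ C_\mu\qquad\text{in turn, where }2^n\leq\mu<2^{n+1}.$$
The intermediate steps ensure that down-sets remain down-sets. Below we write $X[r]$ for the intersection of $X$ with a chord at level $r$, the remaining coordinates being fixed.

\begin{lem}\label{flatten}
Let $A,B\subset Q$ be down-sets, with $\mu$-flattenings $A',B'$ in position $i$.
\begin{enumerate}[(a)]
\item $A',B'$ are down-sets of volumes $|A|,|B|$, and $|(A'+B')\cap Q|\leq|(A+B)\cap Q|$.
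\item Suppose $B$ is $\kappa$-tapered. If $\mu=1$, or if $i=d-1$ and $\mu\leq\kappa$, then $B'$ is $\kappa$-tapered.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to consider a single step, which we again call $C_\mu$. Thus either $\mu=1$, or the sets are down-sets produced by $C_{\nu}$ for some $\nu\in[\mu/2,\mu]$.

(a) Volumes are preserved, and Lemma~\ref{chords} gives $(C_\mu A+C_\mu B)\cap Q\subset C_\mu((A+B)\cap Q)$. It remains to show that $C_\mu A$ is a down-set; the same argument applies to $B$. Monotonicity in the remaining $d-2$ coordinates is clear, so we fix them.

Moving down from level $r$ to level $r-\tau$ decreases $x_i$ by at most $\tau$. So we need the following whenever $A[r]\neq\emptyset$:
$$m(r-\tau)-|A[r-\tau]|\leq\max\big\{m(r)-|A[r]|-\tau,\ \inf I_{r-\tau}\big\}.$$
By splitting the move, we may assume that both levels lie in one of $(0,1]$, $[1,\mu]$ and $[\mu,1+\mu)$. As $A$ is a down-set,
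$$A[r-\tau]\supset(A[r]+[-\tau,0])\cap I_{r-\tau}.$$
In the first range we need $|A[r-\tau]|\geq\min\{|A[r]|,r-\tau\}$, which follows from Lemma~\ref{shadow}(a). In the other two ranges we need $|A[r-\tau]|\geq\min\{|A[r]|+\tau,|I_{r-\tau}|\}$. In the third range this is immediate, since $A[r]+[-\tau,0]\subset I_{r-\tau}$.

The second range matters only if $\mu>1$. In that case $A$ is closed under moves within $Q$ in the direction $\nu e_i-e_{i+1}$. For $0\leq s\leq\tau$, increasing $x_i$ by $s$ in this direction decreases $x_{i+1}$ by $s/\nu\leq(s+\tau)/\mu$. We can then decrease $x_{i+1}$ further to reach level $r-\tau$. Hence $A[r-\tau]\supset(A[r]+[-\tau,\tau])\cap(0,1)$, and Lemma~\ref{shadow}(b) applies.

(b) Here $e_{i+1}/\mu\geq v_{i+1}$ and $B\subset K_\kappa$, so all chords meeting $B$ have level less than $1$. Therefore $C_\mu B=B^\to$, where for bounded open $X\subset O$ we define $X^\to$ by $X^\to[r]=(r-|X[r]|,r)$ on the chords of $O$.

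Fix $\tau>0$ and let $S=B+\tau B$. The one-dimensional Brunn--Minkowski inequality gives $B^\to+\tau B^\to\subset S^\to$. It therefore suffices to prove, for each $l$, that
\begin{equation}\label{need}
(S^\to-\tau v_l)\cap O\subset B^\to.
\end{equation}
We know that $(S-\tau w)\cap O\subset B$ whenever $w\geq w'$ for some $w'\in\Lambda_\kappa$. For $l\notin\{i,i+1\}$, this gives \eqref{need} at once.

For $l=i+1$, the translation fixes $x_i$ and lowers the level by some $s>0$. At level $r-s$, the left side of \eqref{need} is a final interval of length $(|S[r]|-s)_+$. On the other hand $B[r-s]\supset S[r]\cap(0,r-s)$, which has at least this measure.

For $l=i$, the left side of \eqref{need} at level $r-\tau$ is a final interval of length $\min\{|S[r]|,r-\tau\}$. Letting $w$ range over the segment from $e_i$ to $e_{i+1}/\mu$ gives $B[r-\tau]\supset(S[r]+[-\tau,0])\cap(0,r-\tau)$. Now Lemma~\ref{shadow}(a) completes the proof.
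\end{proof}

The next lemma shows that flattening can only get stuck at a simplex.

\begin{lem}\label{rigid}
Suppose that $B$ is $\kappa$-tapered and that $v_i-v_{i+1}\in\cC(B)$ for all $i<d$. Then either $B=K_\kappa$, or $B$ is $\kappa'$-tapered for some $\kappa'>\kappa$.
\end{lem}

\begin{proof}
Rescale the last coordinate so that $v_i=e_i$ for all $i$, and write $\cC=\cC(B)$. We use Lemma~\ref{cone} throughout. In particular, $e_i-e_j\in\cC$ for $i<j$. We must show that $B=\Delta$, or that $B-\theta e_d\subset\cC$ for some $\theta\in(0,1)$.

Let $n$ be the largest index with $e_n\in\ol B$, or $n=0$ if there is none. Then $U:=\co\{e_1,\dots,e_n\}\subset\ol B$. If $n=d$, then $B=\Delta$, so assume $n<d$. Let
$$G=\{g\in\ol B:g_1=\dots=g_n=0\},\qquad\theta=\max_{g\in G}\|g\|.$$
Each $g\in G$ can be moved to $\|g\|e_{n+1}\in\ol B$, so $0<\theta<1$. Also
\begin{equation}\label{gdir}
g-\theta e_d=\sum_lg_l(e_l-e_d)-(\theta-\|g\|)e_d\in\cC\qquad\text{for all }g\in G.
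\end{equation}
This finishes the case $n=0$. For $n\geq1$, we claim that
\begin{equation}\label{join}
\ol B=\{su+(1-s)g:u\in U,\ g\in G,\ s\in[0,1]\}.
\end{equation}
Such a point equals $u+(1-s)(g-u)$, and $g-u\in\cC$ as $B$ is tapered, so it lies in $\ol B$. Conversely, let $x\in\ol B$, and write its projection to the first $n$ coordinates as $su$ with $u\in U$. If $s=1$, then $x=u$. Otherwise $g=x+\frac{s}{1-s}(x-u)$ lies in $G$, since $x-u\in\cC$, and $x=su+(1-s)g$. This proves \eqref{join}.

By \eqref{gdir} and \eqref{join}, it remains to show that $u'-\theta e_d\in\cC$ for each $u'\in U$. Let $x=su+(1-s)g\in\ol B$, and suppose $z=x+\tau(u'-\theta e_d)\in\ol O$. Then $\tau\theta\leq(1-s)g_d\leq(1-s)\theta$. If $\tau<1-s$, then
$$z=su+\tau u'+(1-s-\tau)g',\qquad\text{where}\quad g'=g+\frac{\tau}{1-s-\tau}(g-\theta e_d).$$
Here $g'\in\ol O$ because $z\in\ol O$. So $g'\in G$ by \eqref{gdir}, and $z\in\ol B$ by \eqref{join}. The case $\tau=1-s$ follows by continuity.
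\end{proof}

\begin{proof}[Proof of Proposition~\ref{cube}]
Consider all triples $(A',B',\kappa)$ in which $A',B'\subset Q$ are down-sets of volumes $|A|,|B|$, the set $B'$ is $\kappa$-tapered, and
$$|(A'+B')\cap Q|\leq|(A+B)\cap Q|.$$
One such triple is $(A,B,1)$. As $B'\subset K_\kappa$, every triple has $\kappa\leq\rho$.

The set of triples is compact. Indeed, by lower semicontinuity we need only check that the limit $(B',\kappa)$ of pairs $(B_n,\kappa_n)$ is $\kappa$-tapered. Let $x,y\in B'$ and $z=x+\tau(y-v_i)\in O$, and choose $x'\in B'$ with $x'>x$. For large $n$ we have $x',y\in B_n$, and tapering shows that $B_n$ contains the fixed point $z+(x'-x)/2>z$. So $z\in B'$.

Choose a triple with $\kappa$ maximal and, subject to this, with $\int_{B'}\sum_l(2\rho)^lx_l\,dx$ minimal. By Lemma~\ref{flatten}, we obtain another triple by applying to both sets either the $1$-flattening in a position $i<d-1$, or the $\kappa$-flattening in position $d-1$. Each step $C_\mu$ has $\mu\leq\rho$, so it strictly decreases the integral unless it fixes the set. Hence every step fixes $B'$, and so $v_i-v_{i+1}\in\cC(B')$ for all $i<d$.

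By Lemma~\ref{rigid} and the maximality of $\kappa$, we have $B'=K_\kappa$. Comparing volumes gives $\kappa=\rho$. Now stretch the last coordinate by $\rho$, and apply Lemma~\ref{box} to $A'$ with $\tau=1$.
\end{proof}

\section{Distinct sets: Theorem~\ref{main}}\label{mainsec}

For $a>0$ and $v\geq b>0$, let $\Xi(a,b,v)=b\,\Phi_{v/b}(\lambda+1)$, where $\lambda$ is defined by $a=b\,\Phi_{v/b}(\lambda)$. This is the bound in Theorem~\ref{main}. It is continuous and homogeneous of degree one.

\begin{prop}\label{unfold}
If $B$ is tapered and $A\subset\R^d$ is a non-empty bounded open set, then
$$|A+(B\cup V)|\geq\Xi(|A|,|B|,|\Delta|).$$
\end{prop}

\begin{proof}
Let $\rho=|\Delta|/|B|$. Let $\Psi_0=\Psi$ be as in Proposition~\ref{cube}, extended by zero to $\lambda\leq0$, and put
$$\Psi_{n+1}(\lambda)=\sum_{j\geq0}\Psi_n(\lambda-j).$$
Slicing at integer values of the coordinates shows that
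$$\Psi_n(\lambda)=\big|\lambda K_\rho\cap(\R^n\times(0,1)^{d-n})\big|\qquad\text{for }n\leq d-1\text{ and }\lambda>0.$$
In particular, $\Psi_{d-1}(\lambda)=(\lambda^d-(\lambda-\rho)_+^d)|B|$, and so $\Psi_d=|B|\Phi_\rho$. For $n\leq d-1$, the derivative $\Psi_n'$ measures parallel sections of a convex set, so it is log-concave by the Brunn--Minkowski inequality. For $n\geq1$, the function $\Psi_n$ is strictly increasing on $[0,\infty)$.

We project $B\cup V$ to the group $G_n=\R^n\times\T^{d-n}$, and prove the following by induction on $n$.
\begin{equation}\label{ind}
\begin{gathered}
\text{If $\lambda>0$ and $A\subset G_n$ is bounded and open with $|A|=\Psi_n(\lambda)$,}\\
\text{then $|A+(B\cup V)|\geq\Psi_n(\lambda+1)$.}
\end{gathered}
\end{equation}
The case $n=d$ is the proposition.

Let $n=0$. For $i=1,\dots,d$ in turn, replace the intersection of $A$ with each circle in direction $e_i$ by the arc $(0,\ell)$ of the same length. The fibres of $B$ are already such arcs, so by Raikov's inequality this does not increase $|A+B|$. The result is a down-set in $Q$, and Proposition~\ref{cube} applies.

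Now assume \eqref{ind} for some $n<d$. Let $A\subset G_{n+1}$ have volume $\Psi_{n+1}(\lambda)$, and put $S=A+(B\cup V)$. We must show that $h:=|S|-|A|$ is at least $\Psi_n(\lambda+1)$. Suppose not, and write $h=\Psi_n(r)$ with $0\leq r<\lambda+1$.

Define $\eta$ on $[0,h]$ by $\eta(\Psi_n(x))=\Psi_n(x-1)$ for $0\le x\le r$. Then $\eta$ is non-decreasing and $0\le \eta(s)\leq s$. It is also convex, since its derivative $\Psi_n'(x-1)/\Psi_n'(x)$ is non-decreasing in $x$ by log-concavity.

Let $A^{(j)}$ and $S^{(j)}$ be the open sets of points of $G_n$ with more than $j$ preimages in $A$ and in $S$ respectively. Denote their volumes by $a_j$ and $s_j$, which vanish for $j$ beyond some $N$, and put $a_{-1}=0$. We have
$$A^{(j)}+(B\cup V)\subset S^{(j)},\qquad A^{(j)}\subset S^{(j+1)},$$
the latter because $0,e_{n+1}\in V$. Hence the numbers $h_j:=s_j-a_{j-1}$ for $0\le j\le N$ are non-negative, and they sum to $h$. As $a_j\leq s_j$, we get $s_j\leq h_0+\dots+h_j\leq h$. The induction hypothesis now gives
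$$a_j\leq\eta(s_j)=\eta(a_{j-1}+h_j).$$

Define $\alpha_{-1}=0$ and $\alpha_j=\eta(\alpha_{j-1}+h_j)$, so that $a_j\leq\alpha_j$. Regard the $\alpha_j$ as functions of $(h_0,\dots,h_N)$ on the simplex where these variables are non-negative and sum to $h$. By induction on $j$ they are convex, so their sum is largest at a vertex. At a vertex, the non-zero $\alpha_j$ form an initial part of the sequence $\eta(h),\eta(\eta(h)),\dots$. Therefore
$$|A|=\sum_ja_j\leq\sum_{j\geq1}\Psi_n(r-j)=\Psi_{n+1}(r-1)<\Psi_{n+1}(\lambda),$$
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Equality is attained by \eqref{example}, so it remains to prove that $|A+B|\geq\Xi(|A|,|B|,|\co(B)|)$. Replace $A$ and $B$ by the unions of the closed cubes of a fine grid that meet them. By compactness, this changes $|A|$, $|B|$, $|\co(B)|$ and $|A+B|$ by arbitrarily little. As $\Xi$ is continuous and homogeneous, we may therefore assume that $A$ and $B$ are finite unions of unit lattice cubes.

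Take $D$, $A_q$ and $B_q$ from Lemma~\ref{simplex}, with $q$ large. Apply Lemma~\ref{taper} to $A_q$ and $B_q$, and then apply Proposition~\ref{unfold} to the resulting set $A'$ and the tapered set $\theta B'$. This gives
$$|A_q+(B_q\cup V)|\geq\Xi(|A_q|,\theta^d|B_q|,|\Delta|)\qquad\text{for all }\theta\in(0,1).$$
Let $\theta\to1$, multiply by $D$, and let $q\to\infty$. As $D|\Delta|=|\co(B)|$, the theorem follows.
\end{proof}

\section{Proofs of Theorem~\ref{iterated} and the corollaries}\label{corsec}

\begin{proof}[Proof of Theorem~\ref{iterated}]
The claimed bound is $\Phi_\rho(k)|A|$, and it is an equality for $k=1$. Suppose that $|k\cdot A|=\Phi_\rho(\lambda)|A|$ with $\lambda\geq k$. Theorem~\ref{main}, applied to the pair $k\cdot A$ and $A$, gives
$$|(k+1)\cdot A|\geq\Phi_\rho(\lambda+1)|A|\geq\Phi_\rho(k+1)|A|.$$
Equality holds for the set $B$ in \eqref{example}, since $k\cdot B=A_k$.
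\end{proof}

\begin{proof}[Proof of Corollary~\ref{heavy}]
Let $\rho=|\co(B)|/|B|$, and apply Theorem~\ref{main} to $tA$ and $(1-t)B$. Here $\lambda=t/(1-t)\leq1$, so the theorem reads
$$\delta\geq t^d-\big(1-(1-t)\rho\big)_+^d.$$
As $\delta<t^d$, this is equivalent to $(1-t)(\rho-1)\leq t-(t^d-\delta)^{1/d}$. The examples \eqref{example} with $1\leq\rho<1/(1-t)$ give equality for every $\delta\in[0,t^d)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{light}]
Let $\rho=|\co(A)|/|A|$, and apply Theorem~\ref{main} to $(1-t)B$ and $tA$, in this order. If $\rho\geq\lambda$, then $\Phi_\rho(\lambda)=((1-t)/t)^d$, so the theorem reads
$$\delta_t(A,B)\geq\Gamma_{d,t}-t^d(\lambda+1-\rho)_+^d.$$
Hence $\rho\geq\lambda+1$ implies $\delta_t(A,B)\geq\Gamma_{d,t}$. The examples \eqref{example} give equality in the displayed bound. They have $\delta_t(A,B)<\Gamma_{d,t}$ for $\rho$ just below $\lambda+1$, and $\delta_t(A,B)=\Gamma_{d,t}$ for all $\rho\geq\lambda+1$.
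\end{proof}

\end{document}
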